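\documentclass[a4paper]{article}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sk}{Sk}
\newcommand{\g}{\mathfrak g}
\newcommand{\CC}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\Conf}{\mathrm{Conf}^{\mathrm{fr}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Drinfeld--Kohno Theorem in Higher Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The monodromy of the KZB connection on a closed Riemann surface of any genus is identified with the action of surface braids defined by the quantum group. It extends to a functor from the skein category to microdifferential operators on the moduli of bundles. This functor quantises the Riemann--Hilbert correspondence, and becomes fully faithful after completion at any flat bundle with reductive monodromy. As in Drinfeld's theorem, the inverse level is a formal parameter.
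\end{abstract}

\noindent\textit{MSC2020: 32G34 (primary); 14D20, 17B37, 20F36, 53D55, 57K31.}

\section{Introduction}

The theorem of Kohno \cite{kohno} and Drinfeld \cite{drinfeld} computes the monodromy of the Knizhnik--Zamolodchikov (KZ) connection: braids in the plane act through the $R$-matrix of the quantum group $U_q(\g)$. Here $\g$ is the Lie algebra of a simple group $G$, $q=e^{\pi\sqrt{-1}\hbar}$, and $\hbar=1/(k+h^\vee)$ is the inverse of the shifted level.

Both sides of this statement make sense on a closed Riemann surface $C$ of genus $g$. On one side there is the Knizhnik--Zamolodchikov--Bernard (KZB) connection \cite{bernard,felder}, whose coefficients are differential operators on the moduli of $G$-bundles. On the other side there are the moduli algebras of Alekseev--Grosse--Schomerus \cite{ags}, which quantise the character variety. After Ben-Zvi--Brochier--Jordan \cite{bzbj1,bzbj2} and Cooke \cite{cooke}, they are encoded in the \textit{skein category} $\Sk(C)$ of $U_q(\g)$, where surface braids are automorphisms. The higher genus Drinfeld--Kohno problem asks whether the two sides agree. Such a relation was anticipated by Alekseev--Recknagel--Schomerus \cite{ars}; for genus one see Jordan \cite{jordan} and Brochier--Jordan \cite{bj}, and for its role in quantum Langlands theory see Gaiotto--Teschner \cite{gt}.

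Several neighbouring results are known. Calaque--Enriquez--Etingof \cite{cee} related the genus one monodromy in type $A$ to double affine Hecke algebras, and Humbert \cite{humbert} extended the universal genus one monodromy to tangles. At positive integral level, the finite-dimensional spaces of conformal blocks have been compared with quantum groups at roots of unity \cite{bk,au}. Character varieties have been quantised by means of associators \cite{ls,pulmann}, without reference to a complex structure. Universal connections in higher genera, which are power series at the trivial bundle, were constructed in \cite{enriquez,ds}. We know of no earlier identification of the operator-valued monodromy for $g\geq2$.

The difficulty is that the two sides take values in different algebras, so an isomorphism between these algebras has to be found as well. Already at $\hbar=0$ it is the transcendental Riemann--Hilbert map. We obtain it from an idea of Taniguchi \cite{taniguchi}, who lifted Enriquez' connection to points with tangent vectors by letting two points collide. The lifted connection is \textit{operadic}: a colliding pair behaves as one framed point. For the KZB connection, this means that two strands can be merged into one, coloured by the tensor product. Hence the monodromy extends from braids to ribbon graphs, and these span the whole skein category.

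To state the results, fix a non-empty finite set $D\subset C$ and put $C^\circ=C\setminus D$. Let $M$ be the moduli space of $G$-bundles trivialised along $D$ and without infinitesimal automorphisms. The space $X$ of such bundles with a connection having simple poles on $D$ is a twisted cotangent bundle of $M$. Its quantisation gives a category $\D^\circ$ of $G^D$-invariant microdifferential operators between vector bundles, with quantum Hamiltonian reduction $\D$.

\begin{theorem*}[Theorems \ref{thm:functor}, \ref{thm:closed}]
The monodromy of the framed KZB connection extends canonically to functors
\[
Z^\circ\colon\Sk(C^\circ)\to\D^\circ\quad\text{and}\quad Z\colon\Sk(C)\to\D .
\]
Modulo $\hbar$, they are the pull-back by the Riemann--Hilbert map.
\end{theorem*}

\noindent No expansion in the bundle or the connection is made here: each coefficient of $Z^\circ$ in $\hbar$ is holomorphic on all of $X$.

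\begin{theorem*}[Theorem \ref{thm:main}]
Let $x\in X$ be a connection without poles and with reductive monodromy. Then $Z^\circ$ and $Z$ become fully faithful after completion at $x$. The resulting algebra isomorphisms carry the quantum group representations of the framed surface braid groups to the KZB monodromy.
\end{theorem*}

\noindent Every flat bundle on $C$ occurs in $X$ if $D$ is large enough, and one point suffices when the underlying bundle is semistable. We make no claim about numerical values of $\hbar$.

\medskip
\noindent\textbf{Organisation of the paper.} Section \ref{sec:two} recalls the two quantisations. In Section \ref{sec:conn} we write the KZB connection in a symmetrically ordered form and prove its flatness by a collision argument. Section \ref{sec:op} treats operadicity, and Section \ref{sec:dk} contains the proofs of the theorems above.

\section{Two Quantisations}\label{sec:two}

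Let $G$ be a connected simple complex algebraic group, and $\langle\,,\rangle$ the invariant form on $\g$ for which long roots have square length $2$. We fix an orthonormal basis $(e^a)$, sum over repeated upper indices, and put $\Omega=e^a\otimes e^a$. Lower indices denote tensor factors. We write $x\circ y=\frac12(xy+yx)$ and use the convention
\[
(x\otimes y)_{ii}=x_i\circ y_i .
\]
In particular, $\Omega_{ii}$ is the Casimir operator.

\subsection{Skein Categories}

Let $\mathcal C$ be Drinfeld's ribbon category. Its objects are finite-dimensional $G$-modules and its morphism spaces are $\Hom_G(V,V')[[\hbar]]$. It has the KZ associator, the braiding given by $e^{\pi\sqrt{-1}\hbar\Omega_{12}}$, and the twist $e^{\pi\sqrt{-1}\hbar\Omega_{11}}$. By \cite{drinfeld}, it is equivalent to the ribbon category of $U_q(\g)$-modules which deform $G$-modules.

For a Riemann surface $\Sigma$, let $\Conf_n(\Sigma)$ be the space of $n$ distinct points with non-zero tangent vectors. Local coordinates $z$ on $\Sigma$ give coordinates $(z_i,\lambda_i)$ on it.

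\begin{definition}
An object of $\Sk(\Sigma)$ is a framed configuration $p$ whose points are coloured by $G$-modules $V_1,\dots,V_n$. We put $V_p=V_1\otimes\dots\otimes V_n$. Morphisms are $\CC[[\hbar]]$-linear combinations of $\mathcal C$-coloured ribbon graphs in $\Sigma\times[0,1]$, modulo isotopy and the relations of $\mathcal C$ applied inside balls.
\end{definition}

We use two standard facts; see \cite{bzbj1,bzbj2,cooke}.
\begin{itemize}
\item[(S1)] Let $\pi_1(C^\circ)$ be free of rank $m$. Evaluating graphs on local systems gives, by the Peter--Weyl theorem,
\[
\Sk(C^\circ)(p,p')/\hbar\cong\big(\mathcal O(G^m)\otimes\Hom(V_p,V_{p'})\big)^G .
\]
\item[(S2)] On objects lying in $C^\circ$, the category $\Sk(C)$ is the quotient of $\Sk(C^\circ)$ by the relations $\tau=1$. Here $\tau$ is a braid in which one point makes a small turn around a point of $D$, with constant framing in a coordinate centred there.
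\end{itemize}
We only consider objects lying in $C^\circ$; every object of $\Sk(C)$ is isomorphic to one.

Suppose that the point $(z_n,\lambda_n)$ of $p$ is coloured by $V\otimes V'$. For small $\varepsilon>0$, let $p^\varepsilon$ be obtained by replacing it with $(z_n,\lambda_n)$ coloured by $V$ and $(z_n+\varepsilon\lambda_n,\lambda_n)$ coloured by $V'$. The identity of $V\otimes V'$ defines an isomorphism $p^\varepsilon\to p$, which we call a \textit{merge}.

\begin{definition}\label{def:mon}
Suppose that flat connections on the spaces $\Conf_n(\Sigma)$ are given, with fibres locally identified with $V_p$ up to extension of scalars. A $\CC[[\hbar]]$-linear functor on $\Sk(\Sigma)$ sending $p$ to the fibre at $p$ is a \textit{monodromy functor} if:
\begin{itemize}
\item[(M1)] a framed braid goes to its parallel transport $T$;
\item[(M2)] a coupon on a single vertical strand acts by its label on that factor, and the creation of a trivially coloured point goes to the identity;
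\item[(M3)] a merge $p^{\varepsilon_0}\to p$ goes to $\lim_{\varepsilon\to0}\varepsilon^{-\hbar\Omega_{n,n+1}}\,T(p^{\varepsilon_0}\to p^\varepsilon)$.
\end{itemize}
\end{definition}
Limits are taken in each order of $\hbar$. The morphisms listed, with the inverses of merges, generate $\Sk(\Sigma)$. Hence there is at most one monodromy functor. The genus zero theorem reads as follows.

\begin{theorem}[\cite{drinfeld}; see also \cite{bk} and Section 5 of \cite{taniguchi}]\label{thm:kz}
On a disc in $\CC$, the framed KZ connections $d-\omega$ have a monodromy functor, where
\begin{equation}\label{eq:kz}
\omega=\hbar\sum_{i<j}\Omega_{ij}\,d\log(z_i-z_j)+\frac\hbar2\sum_i\Omega_{ii}\,d\log\lambda_i .
\end{equation}
\end{theorem}
It is the Reshetikhin--Turaev functor of $\mathcal C$, conjugated by Drinfeld's normalised solutions in the asymptotic zones.

\subsection{Twisted Differential Operators}

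Let $M$ be the moduli space of holomorphic $G$-bundles $E$ on $C$ which are trivialised along $D$ and satisfy $H^0(\ad E(-D))=0$. It is a possibly non-Hausdorff complex manifold with an action of $G^D$ and a universal bundle, again denoted by $E$. The Kodaira--Spencer map identifies its tangent space with $H^1(\ad E(-D))$. Below, $S$ is a polydisc in $M$.

Let $X\to M$ be the space of connections with at most simple poles on $D$. By Serre duality it is a torsor under $T^*M=H^0(\ad E\otimes K_C(D))$. Let $X_0\subset X$ be the locus of connections without poles. In a local trivialisation of $E$, we write the tautological connection as $d-A(z)\,dz$. Trivialisations near $D$ are always chosen to extend the given one.

We describe the symplectic structure of $X$ in the form we need; compare \cite{bzf}. For a non-empty finite set $P\subset C^\circ$, let $\mathfrak b_P$ consist of the $G$-invariant lifts to $E|_{C\times S}$ of holomorphic vector fields on $S$, with poles allowed along $P\times S$. In a local trivialisation, $u\in\mathfrak b_P$ acts on associated bundles as $\xi_u+f_u$, where $\xi_u$ is the vector field on $S$ and $f_u$ is a $\g$-valued function. Thus
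\[
f_{[u,v]}=\xi_uf_v-\xi_vf_u+[f_u,f_v].
\]
Since $H^0(\ad E(-D))=0$ and the Kodaira--Spencer map is bijective, we have:
\begin{itemize}
\item[($*$)] The polar parts of $f_u$ along $P$ and its values on $D$ can be prescribed freely, and they determine $u$.
\end{itemize}
Equivalently, one prescribes a section of $\ad E(*P)/\ad E(-D)$. By base change, $u$ depends holomorphically on such data, also when the points of $P$ move.

Fix trivialisations near $P\cup D$, and put
\[
h_u=-\sum_{P\cup D}\Res\langle f_u,A\rangle dz,\qquad c(u,v)=-\sum_{P\cup D}\Res\langle f_u,\partial_zf_v\rangle dz .
\]
Let $\mathcal P$ be the sheaf on $M$ of fibrewise affine functions on $X$. We have $h_u\in\mathcal P$, and we fix the sign in Serre duality so that the linear part of $h_u$ is $\xi_u$.

\begin{lemma}\label{lem:poisson}
There is a unique Lie algebroid bracket on $\mathcal P$, with the linear part as its anchor, such that $\mathcal O_S$ is abelian and
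\begin{equation}\label{eq:poisson}
\{h_u,h_v\}=h_{[u,v]}+c(u,v),\qquad\{h_u,\varphi\}=\xi_u\varphi\quad(\varphi\in\mathcal O_S).
\end{equation}
It does not depend on $P$ or on the trivialisations.
\end{lemma}
\begin{proof}
The Kac--Moody cocycle $c$ is $\mathcal O_S$-bilinear and commutes with differentiation along $S$, so \eqref{eq:poisson} defines a Lie algebroid $\mathfrak b_P\oplus\mathcal O_S$. The map $(u,\varphi)\mapsto h_u+\varphi$ onto $\mathcal P$ has kernel $\{(u,-h_u):\xi_u=0\}$. We check that the kernel is an ideal.

Let $\xi_u=0$, so that $f_u$ is a global meromorphic section of $\ad E$. Choose a holomorphic section $A$ of $X$ over $S$. The commutator of $v$ with this connection gives a global meromorphic section $(\xi_vA+\partial_zf_v+[f_v,A])dz$ of $\ad E\otimes K_C$. Pairing it with $f_u$ and applying the residue theorem, we obtain
\[
\xi_vh_u=-\sum\Res\big(\langle\xi_vf_u-[f_u,f_v],A\rangle-\langle f_u,\partial_zf_v\rangle\big)dz=-h_{[u,v]}-c(u,v),
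\]
as required.

The trivialisation near $D$ affects neither $h$ nor $c$. If $P$ and $P'$ are disjoint, the brackets defined by $P$ and by $P'$ both agree with the one defined by $P\cup P'$. This gives the independence.
\end{proof}

For $y\in\g^D$, let $v_y$ be the lift without poles whose values on $D$ are $y$. These vector fields generate the action of $G^D$. The functions $\mu_y=h_{v_y}=-\langle y,\Res_DA\rangle$ form its moment map. Indeed, the action preserves the tautological connection, so $y$ sends $A$ to $-\partial_zf-[f,A]$ with $f=f_{v_y}$. For $u$ with $f_u|_D=0$, it therefore sends $h_u$ to
\[
-\sum_P\Res\big(\langle\xi_{v_y}f_u+[f,f_u],A\rangle-\langle f_u,\partial_zf\rangle\big)dz=h_{[v_y,u]}+c(v_y,u).
\]

\begin{definition}
Consider the algebra generated over $\mathcal O_M[[\hbar]]$ by symbols $\hat h$, linear in $h\in\mathcal P$, with the relations
\begin{equation}\label{eq:tdo}
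\hat\varphi=\varphi,\qquad\widehat{\varphi h}=\varphi\circ\hat h,\qquad[\hat h,\hat h']=\hbar\,\widehat{\{h,h'\}}\qquad(\varphi\in\mathcal O_M).
\end{equation}
It consists of $\hbar$-differential operators on half-forms, twisted by $\mathcal P$. We denote by $\W$ its microlocalisation, a sheaf of algebras on $X$.
\end{definition}
Explicitly, coordinates on $S$ and a flat splitting of $\mathcal P$ identify $X|_S$ with $T^*S$, and $\W$ with $\mathcal O_X[[\hbar]]$ under the Moyal product, so that $\hat h=h$. Changes of chart act by differential operators in each order of $\hbar$; see \cite{ps}.

\begin{definition}
The objects of $\D^\circ$ are $G^D$-equivariant vector bundles $\V$ on $M$. Its morphisms are the $G^D$-invariant maps of right $\W$-modules $\V\otimes_{\mathcal O_M}\W\to\V'\otimes_{\mathcal O_M}\W$. Locally they are matrices over $\W$.
\end{definition}
A coloured configuration $p$ gives the object $\V_p=\bigotimes_iE_{p_i}\times^GV_i$. For $o\in D$, we write $V_o=E_o\times^GV$, which is a trivial bundle with a non-trivial action.

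If $y\in\g^D$ acts on $\V$ locally by a vector field plus a matrix $m_y$, put $J_y=\hat\mu_y+\hbar m_y$. Then $\hbar^{-1}[J_y,-]$ is the infinitesimal action on operators, so morphisms commute with $J_y$. Let $J^a_o$ correspond to $e^a$ placed at $o$. The morphism $J_o=e^a\otimes J_o^a\colon\V\to\g_o\otimes\V$ is natural in $\V$. Hence the sums $\sum_o\phi_oJ_o$, with $\phi_o$ invariant, form a two-sided ideal $\mathcal J$.

\begin{definition}
The quantum Hamiltonian reduction $\D$ has the same objects as $\D^\circ$. Its morphisms are the germs along $X_0$ of invariant operators, modulo $\mathcal J$.
\end{definition}

\section{The Framed KZB Connection}\label{sec:conn}

Let $U\subset C^\circ$ be a finite disjoint union of discs, each identified with the unit disc by a coordinate $z$. Trivialise $E$ over $U\times S$. For $w\in U$, let $u^a(w)=\xi^a(w)+f^a(w;z)$ be the lift given by ($*$) whose only polar part is $e^a/(w-z)$ and whose values on $D$ vanish. Then $h_{u^a(w)}=A^a(w):=\langle e^a,A(w)\rangle$. Put
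\[
r(w,z)=e^a\otimes f^a(w;z),\qquad
\rho(w,z)=\begin{cases}r(w,z)-\dfrac{\Omega}{w-z}&\text{if $w,z$ lie in the same disc,}\\ r(w,z)&\text{otherwise.}\end{cases}
\]
The function $\rho$ is holomorphic on $U^2\times S$. We abbreviate
\[
A_i=e^a_iA^a(z_i),\qquad\xi_i=e_i^a\xi^a(z_i),\qquad r_{ij}=r(z_i,z_j)_{ij},\qquad\rho_{ij}=\rho(z_i,z_j)_{ij},\qquad\partial_i=\partial/\partial z_i .
\]

\begin{lemma}\label{lem:ybe}
For distinct points we have, in $\g^{\otimes2}$ and $\g^{\otimes3}$ respectively,
\begin{gather}
\{A_1,A_2\}=[r_{21},A_1]+[A_2,r_{12}]+\partial_1r_{21}-\partial_2r_{12},\label{eq:lax}\\
\xi_1r_{23}-\xi_2r_{13}+[r_{13},r_{21}+r_{23}]+[r_{12},r_{23}]=0.\label{eq:ybe}
\end{gather}
\end{lemma}
\begin{proof}
Comparing polar parts and using ($*$), we find
\[
[u^a(z_1),u^b(z_2)]=\langle[e^a,f^b(z_2;z_1)],e^c\rangle\,u^c(z_1)+\langle[f^a(z_1;z_2),e^b],e^c\rangle\,u^c(z_2).
\]
Multiplying by $e_1^ae_2^b$ and evaluating the $\g$-valued parts at $z_3$ gives \eqref{eq:ybe}. We also have
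\[
c(u^a(z_1),u^b(z_2))=\langle e^a,\partial_1f^b(z_2;z_1)\rangle-\langle\partial_2f^a(z_1;z_2),e^b\rangle .
\]
Substituting both formulae into \eqref{eq:poisson} gives \eqref{eq:lax}.
\end{proof}

\begin{definition}
The \textit{framed KZB connection} on $\V_p\otimes\W$ is $d-\alpha$, where on $\Conf_n(U)$
\[
\alpha=\omega+\zeta,\qquad\zeta=\sum_i\Big(\hat A_i+\hbar\sum_j\rho_{ij}\Big)dz_i .
\]
Here $\omega$ is given by \eqref{eq:kz}, with the first sum restricted to pairs in the same disc. The sum over $j$ includes $j=i$.
\end{definition}
The coefficient of $dz_i$ in $\alpha$ is
\[
H_i=\hat A_i+\hbar B_i,\qquad B_i=\rho_{ii}+\sum_{j\neq i}r_{ij}.
\]
The relation with the usual Sugawara formula is explained in Remark \ref{rem:sugawara}.

\begin{theorem}\label{thm:flat}
\begin{enumerate}
\item[(1)] The connection $d-\alpha$ does not depend on the coordinates or on the trivialisation. Hence it is defined on $\Conf_n(C^\circ)$, globally over $X$, and it is $G^D$-invariant.
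\item[(2)] It is flat.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The form $u^a(w)\,dw$ does not depend on the coordinate, so neither do $\hat A_idz_i$ and $r_{ij}dz_i$. For another coordinate $t(z)$ we have
\[
\lim_{z\to w}\Big(\frac{dt(w)}{t(w)-t(z)}-\frac{dw}{w-z}\Big)=\frac12\,d\log t'(w).
\]
Thus $\rho_{ii}dz_i$ changes by $-\frac12\Omega_{ii}\,d\log t'(z_i)$. Since $\lambda_i$ is multiplied by $t'(z_i)$, the framing term cancels this change.

Next we change the trivialisation by $\gamma\colon U\times S\to G$, marking new quantities with a prime. For a lift $u$ vanishing on $D$ whose only polar part is $y/(z_i-z)$, put
\[
K_u=\hat h_u+\hbar\sum_jf_u(z_j)_j ,
\]
where $f_u(z_i)$ means the constant term of the Laurent expansion. Then $H_i=e_i^a\circ K_{u^a(z_i)}$ and $K_{\varphi u}=\varphi\circ K_u$. Put
\[
\Gamma=\prod_j\gamma(z_j)_j,\qquad\beta=(\partial_z\gamma\,\gamma^{-1})(z_i),\qquad y'=\mathrm{Ad}_{\gamma(z_i)}y .
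\]
From $f'_u=\gamma f_u\gamma^{-1}-(\xi_u\gamma)\gamma^{-1}$ and $A'=\gamma A\gamma^{-1}+\partial_z\gamma\,\gamma^{-1}$ we obtain
\[
K'_u=\Gamma K_u\Gamma^{-1}+\langle y',\beta\rangle-\hbar[\beta,y']_i .
\]
Write $\mathrm{Ad}_{\gamma(z_i)}^{-1}e^a=\varphi^{ab}e^b$, so that $u'^a=\varphi^{ab}u^b$ and $(\varphi^{ab})$ is orthogonal. For a matrix function $m$ and a scalar function $\varphi$ we have $m\circ(\varphi\circ K_u)=(m\varphi)\circ K_u$, because $[K_u,\varphi]$ is a scalar function. Therefore
\[
H'_i=\Gamma\big((\varphi^{ac}e_i^c)\circ(\varphi^{ab}\circ K_{u^b})\big)\Gamma^{-1}+\beta_i-\hbar\,e^a_i\circ[\beta,e^a]_i=\Gamma H_i\Gamma^{-1}+(\partial_i\Gamma)\Gamma^{-1},
\]
where we used that $e^a\otimes[\beta,e^a]$ is antisymmetric. This is the required transformation rule.

(2) The framing terms are closed and central, so it suffices to show $\partial_2H_1-\partial_1H_2+[H_1,H_2]=0$. By \eqref{eq:tdo},
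\[
[\hat A_1,\hat A_2]=\hbar\widehat{\{A_1,A_2\}},\qquad[\hat A_1,B_2]=\widehat{[A_1,r_{21}]}+\hbar\,\xi_1\circ B_2,
\]
where $\xi_1\circ B_2=e_1^a\circ(\xi^a(z_1)B_2)$. The terms with one explicit factor $\hbar$ cancel by \eqref{eq:lax}. What remains is $\hbar^2$ times
\[
\xi_1\circ B_2-\xi_2\circ B_1+[B_1,B_2].
\]
The terms involving a third point $j$ form the left-hand side of \eqref{eq:ybe} for $(1,2,j)$, and so they vanish.

For the other terms, write $r_{12}=s_1t_2$ and $r_{21}=s'_1t'_2$, suppressing sums. Then
\[
[r_{12},r_{21}]=(s\circ s')_1[t,t']_2+[s,s']_1(t\circ t')_2 .
\]
Hence these terms add up to $Y_{12}-Y_{21}$, where
\[
Y_{12}=\xi_1\circ r_{21}-\xi_2\rho_{11}+[\rho_{11},r_{21}]+(s\circ s')_1[t,t']_2 .
\]
Now let $z_3\to z_1$ in \eqref{eq:ybe}, and multiply the first and third factors by $\circ$. The pole of $r_{13}$ is killed by $\xi_2$. By the invariance of $\Omega$, its only contribution is
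\[
\lim_{z_3\to z_1}\frac{[\Omega_{13},r_{21}+r_{23}]}{z_1-z_3}=-[\Omega_{13},\partial_3r_{23}]\big|_{z_3=z_1}.
\]
This is antisymmetric in the first and third factors, so it is killed by $\circ$. The remaining terms give $Y_{12}=0$. By symmetry $Y_{21}=0$.
\end{proof}

Parallel transport is defined by solving $dT=\alpha T$ order by order in $\hbar$. At each order this is an inhomogeneous linear differential equation with homogeneous part $d-\sum A_idz_i$, depending holomorphically on a point of $X$. Thus a path from $p$ to $p'$ gives an isomorphism $\V_p\to\V_{p'}$ in $\D^\circ$. Its reduction modulo $\hbar$ is the holonomy of the tautological connection.

\section{Collision of Points: Operadicity}\label{sec:op}

The next two statements are the counterparts of the operadicity and uniqueness theorems in Section 4 of \cite{taniguchi}. Given colours $V_1,\dots,V_{n+1}$, a bar refers to the colours $V_1,\dots,V_{n-1},V_n\otimes V_{n+1}$.

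\begin{theorem}\label{thm:operadic}
The form $\zeta$ is holomorphic on $U^{n+1}$, and its restriction to $\{z_n=z_{n+1}\}$ is $\bar\zeta$. Consequently $\alpha$ is operadic: its pull-back by $p\mapsto p^\varepsilon$ converges to $\bar\alpha$ as $\varepsilon\to0$.
\end{theorem}
\begin{proof}
For $s,t\in\g$, the element $s\circ t$ acts on $V_n\otimes V_{n+1}$ as
\[
(s\circ t)_n+(s\circ t)_{n+1}+s_nt_{n+1}+s_{n+1}t_n .
\]
Hence $\bar\rho_{nn}=\rho_{nn}+\rho_{n+1,n+1}+\rho_{n,n+1}+\rho_{n+1,n}$ on the diagonal. The other terms of $\zeta$ are linear in each factor, and the first claim follows. In $\omega$, the form $d\log(z_n-z_{n+1})$ pulls back to $d\log\lambda_n$, and $\bar\Omega_{nn}=\Omega_{nn}+2\Omega_{n,n+1}+\Omega_{n+1,n+1}$. This gives the second claim.
\end{proof}

\begin{theorem}\label{thm:unique}
Let $\theta$ be a section of $\mathrm U(\ad E)\otimes K_C(D)[[\hbar]]$ over $C\times S$, where $\mathrm U$ denotes the enveloping algebra. Put $\alpha'=\alpha+\sum_i\theta(p_i)_i$.
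\begin{enumerate}
\item[(1)] If $\alpha'$ is operadic, then $\theta$ takes values in $\ad E$, and so is a $1$-form on $S$.
\item[(2)] If $\theta$ takes values in $\ad E$ and $\alpha'$ is flat, then this $1$-form is closed. Moreover, $\alpha'$ is the image of $\alpha$ under the automorphism $\hat h_u\mapsto\hat h_u+\theta(\xi_u)$ of the algebra \eqref{eq:tdo}.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Theorem \ref{thm:operadic}, $\theta$ acts on every $V\otimes V'$ as $\theta\otimes1+1\otimes\theta$. Hence it is primitive.

(2) The form $\alpha'$ is obtained from $\alpha$ by the stated substitution. The new operators satisfy \eqref{eq:tdo}, except that commutators acquire the term $\hbar\,d\theta(\xi_u,\xi_v)$. By the proof of Theorem \ref{thm:flat}, the curvature is then $\hbar\,e_1^ae_2^b\,d\theta(\xi^a(z_1),\xi^b(z_2))$. The vectors $\xi^a(z)$ span the tangent space of $S$, so flatness means $d\theta=0$.
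\end{proof}

\begin{remark}\label{rem:sugawara}
The usual KZB connection is the flat connection given by the Sugawara formula \cite{felder,bzf}. In our notation its coefficients are $e_i^a\tilde K^a$, where $\hbar^{-1}\tilde K^a$ is the action of $u^a(z_i)$ on $\V_p$ twisted by the line bundle of level $k$. Once that line bundle is trivialised over $S$, the operator $\tilde K^a$ differs from $K_{u^a(z_i)}$ by a scalar function. Replacing the product by $\circ$ adds a term in $\g$ acting on $V_i$. Theorem \ref{thm:unique} (2) therefore identifies the usual connection with $d-\alpha$. The half-forms in \eqref{eq:tdo} account for the shift from $k$ to $k+h^\vee$.
\end{remark}

Operadicity allows us to remove $\zeta$ by a gauge transformation which is regular on the diagonals. A similar transformation appears in Section 5 of \cite{taniguchi}.

\begin{lemma}\label{lem:gauge}
There are invertible holomorphic functions $Q$ on $U^n$, with values in $\W(X|_S)\otimes\mathrm{End}(V_p)$, such that:
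\begin{enumerate}
\item[(1)] $dQ=\alpha Q-Q\omega$;
\item[(2)] $Q$ is natural in each colour, and is unchanged when a trivially coloured point is added;
\item[(3)] the restriction of $Q$ to $\{z_n=z_{n+1}\}$ is $\bar Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each component of $U^n$ is a polydisc. Let $\mathcal E=\sum z_i\partial_i$, let $a=\iota_{\mathcal E}\zeta$, and let $\Omega_U$ be the sum of the $\Omega_{ij}$ over pairs $i<j$ in the same disc. Consider
\begin{equation}\label{eq:euler}
\mathcal EQ=aQ+\hbar[\Omega_U,Q],\qquad Q(0)=1 .
\end{equation}
In order $\hbar^k$ this reads $\mathcal EQ_k=a_0Q_k+b_k$, where $b_k$ is determined by the lower orders. Both $a_0$ and $b_k$ vanish at the origin. Along a ray $t\mapsto tz$, division by $t$ therefore gives a non-singular linear equation. Hence \eqref{eq:euler} has a unique solution, and it is holomorphic and invertible.

Uniqueness gives (2). In particular $\bar Q$ commutes with $\Omega_{n,n+1}$. We have $\Omega_U=\bar\Omega_U+\Omega_{n,n+1}$, and $a$ restricts to $\bar a$ by Theorem \ref{thm:operadic}. Thus $\bar Q$ solves \eqref{eq:euler} on the diagonal, which gives (3).

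For (1), put $\eta=dQ-\zeta Q-[\omega,Q]$. Then $\iota_{\mathcal E}\eta=0$. Since $\alpha$ and $\omega$ are flat, Cartan's formula gives
\[
L_{\mathcal E}\eta=a\eta+\hbar[\Omega_U,\eta].
\]
Fix $z$ outside the diagonals and a tangent vector $v$. The function $t\mapsto\eta_{tz}(tv)$ satisfies the differential equation in \eqref{eq:euler}. It tends to $0$ with $t$, because $\omega$ is invariant under dilations and $Q(0)=1$. By induction on the order in $\hbar$, it vanishes.
\end{proof}

\section{The Genus $g$ Drinfeld--Kohno Functor}\label{sec:dk}

\subsection{From Braids to Ribbon Graphs}

\begin{theorem}\label{thm:functor}
The framed KZB connections have a monodromy functor $Z^\circ\colon\Sk(C^\circ)\to\D^\circ$. Modulo $\hbar$, it evaluates a graph on the tautological connection.
\end{theorem}
\begin{proof}
\textbf{Step 1:} Condition (M3) is intrinsic. A change of coordinate moves $p^\varepsilon$ along a path on which $z_{n+1}-z_n$ and $\lambda_{n+1}$ change by factors $1+O(\varepsilon)$. The transport along it is $1+O(\varepsilon)$. A change of trivialisation acts at $p^\varepsilon$ by $\bar\Gamma(1+O(\varepsilon))$, and $\bar\Gamma$ commutes with $\Omega_{n,n+1}$. In each order of $\hbar$, conjugation by $\varepsilon^{\hbar\Omega_{n,n+1}}$ only introduces powers of $\log\varepsilon$. So these errors disappear in the limit.

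\textbf{Step 2:} Let $U$ be as in Section \ref{sec:conn}. Taking the tensor product over the discs in Theorem \ref{thm:kz}, we obtain a monodromy functor $Z_{\mathrm{KZ}}$ for $\omega$ on $\Sk(U)$. For $\phi\colon p\to p'$, put
\[
Z_U(\phi)=Q(p')\,Z_{\mathrm{KZ}}(\phi)\,Q(p)^{-1}.
\]
Conditions (M1) and (M2) follow from Lemma \ref{lem:gauge} (1) and (2). By (3), we have $Q(p^\varepsilon)=\bar Q(p)+O(\varepsilon)$. Since $\bar Q$ commutes with $\Omega_{n,n+1}$,
\[
\lim_{\varepsilon\to0}\varepsilon^{-\hbar\Omega_{n,n+1}}Q(p^\varepsilon)\,\varepsilon^{\hbar\Omega_{n,n+1}}=\bar Q(p),
\]
and (M3) follows. A monodromy functor is unique. Hence $Z_U$ is independent of all choices, is defined over all of $X$, is $G^D$-invariant, and is compatible with inclusions $U\subset U'$.

\textbf{Step 3:} Take a ribbon graph in $C^\circ\times[0,1]$, with its coupons shrunk to framed vertices. In general position, it meets each level in finitely many points. By compactness we can cut it at generic levels into slices, each lying over some $U$. We define $Z^\circ$ by composing the values of $Z_U$ on the slices. Two such decompositions have a common refinement, with smaller sets $U$, so they give the same value.

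A generic isotopy preserves the finiteness condition. It is therefore a sequence of short isotopies, during each of which the same levels and the same sets $U$ can be used. In a short isotopy, a slice changes only by an isotopy over its $U$ and by the braids traced on its two boundary levels. By (M1), these braids cancel between adjacent slices. Finally, a ball in which a skein relation is applied can be shrunk into one slice, where $Z_U$ respects the relation. Hence $Z^\circ$ is a well-defined functor.

The statement modulo $\hbar$ holds on the generators in (M1)--(M3).
\end{proof}

\subsection{Filling the Punctures}

Let $o\in D$, and choose a coordinate centred at $o$. Let $p=(p_1,p'')$ be a configuration whose first point is close to $o$ and coloured by $V$. Let $\tau$ be the braid of (S2) which moves this point.

\begin{lemma}\label{lem:puncture}
On a neighbourhood of $X_0$ there are an invariant isomorphism $F\colon V_o\otimes\V_{p''}\to\V_p$ and an invariant automorphism $\Phi$ of $V_o\otimes\V_{p''}$ such that
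\[
Z^\circ(\tau)-1=F\,\Phi N\,F^{-1},\qquad N=-e^a_1J_o^a .
\]
\end{lemma}
\begin{proof}
Let $v^a$ be the lift $v_y$ for $y=e^a$ placed at $o$. Near $o$, the $\g$-valued part of $u^a(z_1)+v^a/z_1$ is $e^a/(z_1-z)$ plus a holomorphic function vanishing at $z=0$. These data for ($*$) are holomorphic in $z_1$ at $0$, and hence so is the lift. From $H_1=e_1^a\circ K_{u^a(z_1)}$ we get
\[
H_1=-\frac{e_1^a\circ J_o^a}{z_1}+H^{\mathrm{reg}}(z_1),
\]
with $H^{\mathrm{reg}}$ holomorphic at $0$. We may omit the symbol $\circ$, since $[e^a_1,J^a_o]=\hbar[e^a,e^a]_1=0$. Thus the residue is $N$.

Modulo $\hbar$, the operator $N$ is $(\Res_oA)_1$, which vanishes on $X_0$. Near $X_0$, therefore, $k-\ad(\Res_oA)_1$ is invertible for all integers $k\geq1$. Frobenius' method, applied in each order of $\hbar$, gives a unique holomorphic $F(z_1)$ with
\[
\partial_1F=H_1F-FN/z_1,\qquad F(0)=1 .
\]
By uniqueness, $F$ is independent of the trivialisation and invariant. The function $F\exp(N\log z_1)$ is horizontal, so $Z^\circ(\tau)=F\exp(2\pi\sqrt{-1}N)F^{-1}$. Take $\Phi=\int_0^{2\pi\sqrt{-1}}\exp(tN)\,dt$. Modulo $\hbar$ it equals $2\pi\sqrt{-1}$ on $X_0$, so it is invertible near $X_0$.
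\end{proof}

\begin{theorem}\label{thm:closed}
The functor $Z^\circ$ descends to a functor $Z\colon\Sk(C)\to\D$.
\end{theorem}
\begin{proof}
We have $N\in\mathcal J$, so this follows from (S2) and Lemma \ref{lem:puncture}.
\end{proof}

\subsection{The Comparison Theorem}

Fix $x\in X_0$ whose monodromy group has reductive Zariski closure. Its stabiliser $G_x\subset G^D$ is isomorphic to the centraliser of the monodromy.

For $\Sigma=C^\circ$ or $C$, let $\mathcal I$ be the ideal of $\Sk(\Sigma)$ consisting of the morphisms whose reduction modulo $\hbar$ vanishes on the local system of $x$. Put
\[
\widehat{\Sk}(\Sigma)=\varprojlim\Sk(\Sigma)/\mathcal I^k .
\]
Let $\widehat\W_x$ be the completion of the stalk $\W_x$ at its maximal ideal. We define $\widehat\D^\circ$ as we defined $\D^\circ$, using matrices over $\widehat\W_x$ which are invariant under $\g^D$ and $G_x$. Its quotient by $\mathcal J$ is denoted by $\widehat\D$.

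\begin{theorem}\label{thm:main}
For all coloured framed configurations $p,p'$, the functors $Z^\circ$ and $Z$ induce isomorphisms
\[
\widehat{\Sk}(C^\circ)(p,p')\cong\widehat\D^\circ(\V_p,\V_{p'})\quad\text{and}\quad\widehat{\Sk}(C)(p,p')\cong\widehat\D(\V_p,\V_{p'}).
\]
They respect composition and send each framed braid to its KZB monodromy.
\end{theorem}
\begin{proof}
The ideal $\mathcal I$ is sent to matrices over the maximal ideal of $\widehat\W_x$, so the maps are defined and continuous. Only bijectivity needs a proof.

\textbf{Step 1:} We compare the classical limits. Consider $G$-local systems on $C^\circ$ over local Artinian $\CC$-algebras $B$, with reduction isomorphic to that of $x$. Let $\mathcal F$ be the space of rules which assign to each of them a $B$-linear map from its fibre $V_p$ to its fibre $V_{p'}$, compatibly with isomorphisms and base change.

The monodromy of $x$ has a closed orbit in $G^m$. Let $I\subset\mathcal O(G^m)$ be its ideal, and write $L=\Hom(V_p,V_{p'})$. Under (S1), the image of $\mathcal I^k$ is $(I^k\otimes L)^G$. Indeed, by reductivity an element of this space lifts to $(W^{\otimes k}\otimes L)^G$ for some finite-dimensional submodule $W\subset I$. It thus factors through $k$ tautological morphisms $V''\to W^*\otimes V''$, each of which vanishes on the orbit. The other inclusion is clear. Hence
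\begin{equation}\label{eq:betti}
\Sk(C^\circ)(p,p')/(\hbar,\mathcal I^k)=\big(\mathcal O(G^m)/I^k\otimes L\big)^G .
\end{equation}
By Luna's slice theorem \cite{luna}, the infinitesimal neighbourhoods of the orbit are induced from Artinian $G_x$-schemes. So the spaces \eqref{eq:betti} are finite-dimensional, and their limit is $\mathcal F$.

On the other side, consider a local system over $B$ as above. Its monodromy around a point of $D$ is congruent to $1$, so it has a unique logarithm in $\g\otimes\mathfrak m_B$. By Deligne's extension \cite{deligne}, such local systems are equivalent to deformations of $x$ as a bundle with logarithmic connection. Adding a trivialisation along $D$ gives the $B$-points of $X$ at $x$. Hence $\mathcal F$ is also the space of $(\g^D,G_x)$-invariants in $\widehat{\mathcal O}_{X,x}\otimes L$. By Theorem \ref{thm:functor}, $Z^\circ$ induces the identity of $\mathcal F$.

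\textbf{Step 2:} We treat $C^\circ$. Put $\mathsf A=\widehat{\Sk}(C^\circ)(p,p')$ and $\mathsf B=\widehat\D^\circ(\V_p,\V_{p'})$. The quotient $\Sk(C^\circ)(p,p')/\mathcal I^k$ is killed by $\hbar^k$, so it is finite-dimensional by \eqref{eq:betti}. Thus $\mathsf A$ is linearly compact, it is $\hbar$-adically complete and separated, and $\mathsf A/\hbar\mathsf A=\mathcal F$.

The module $\mathsf B$ is the space of invariants in $\widehat\W_x\otimes L$. It is therefore separated and without $\hbar$-torsion, and $\mathsf B/\hbar\mathsf B$ embeds in $\mathcal F$. By Step 1, the composition
\[
\mathsf A/\hbar\mathsf A\to\mathsf B/\hbar\mathsf B\hookrightarrow\mathcal F
\]
is bijective, so the first arrow is bijective. Successive approximation shows that $\mathsf A\to\mathsf B$ is surjective. An element of its kernel is $\hbar$ times another element of the kernel, since $\mathsf B$ has no torsion. The kernel thus lies in $\bigcap_k\hbar^k\mathsf A=0$.

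\textbf{Step 3:} We treat $C$. By (S2) and linear compactness, $\widehat{\Sk}(C)$ is the quotient of $\widehat{\Sk}(C^\circ)$ by the closed ideal generated by the elements $\tau-1$. By Step 2, we regard it as an ideal $\mathcal K$ in the full subcategory of $\widehat\D^\circ$ on the objects $\V_p$. We must show that $\mathcal K=\mathcal J$ there.

The ideal $\mathcal J$ is closed, being a continuous image of a linearly compact space. So $\mathcal K\subset\mathcal J$ by Lemma \ref{lem:puncture}. For the converse, it suffices to factor $J_o\colon\V_p\to\g_o\otimes\V_p$ through some $Z^\circ(\tau)-1$ in $\widehat\D^\circ$.

Take $V=\g$, and let $\mathrm{pr}\colon V\otimes V^*\to\g$ be an equivariant left inverse of the action map $\g\to\mathrm{End}(V)$. The coevaluation $\mathrm{coev}\colon\V_p\to V_o\otimes V_o^*\otimes\V_p$ is invariant, so it commutes with $J_o^a$. Therefore
\[
J_o=-\mathrm{pr}\cdot N\cdot\mathrm{coev},
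\]
where $N=-e_1^aJ_o^a$ acts on $V_o\otimes V_o^*\otimes\V_p$.

Lemma \ref{lem:puncture} gives an invariant isomorphism $V_o^*\otimes\V_p\cong\V_{p''}$, where $p''$ is $p$ with an extra point coloured by $V^*$. Its tensor product with the identity of $V_o$ commutes with $e_1^a$ and $J_o^a$. It thus identifies our $N$ with the operator $N$ on $V_o\otimes\V_{p''}$. A second application of Lemma \ref{lem:puncture} writes the latter as $\Phi^{-1}F^{-1}(Z^\circ(\tau)-1)F$. This is the required factorisation.
\end{proof}

The proof does not need the moment map to be flat, so it includes genus one and the singular points of the character variety. At the trivial connection, it turns the multiplicative Hamiltonian reduction into an additive one.

\begin{corollary}
Let $\widehat{\mathbb W}$ be the Weyl algebra of $T^*(\g^{\oplus g})$ over $\CC[[\hbar]]$, completed at the origin. At the trivial local system, $\widehat{\Sk}(C)(p,p)$ is isomorphic to the quantum Hamiltonian reduction of $\widehat{\mathbb W}\otimes\mathrm{End}(V_p)$ by $G$. The isomorphism carries the quantum group action of the framed pure braid group of $C$ to the KZB monodromy.
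\end{corollary}
\begin{proof}
Take $D=\{o\}$. Then $G_x=G$, and the tangent space of $M$ is $H^1(\mathcal O_C(-o))\otimes\g\cong\g^{\oplus g}$. Since $G$ is reductive, we can choose formal coordinates on $M$, a trivialisation of $\V_p$, and a flat splitting of $\mathcal P$ through $x$, all equivariantly. They identify $\widehat\W_x$ with $\widehat{\mathbb W}$. The quantum moment map is unique because $\g$ is semisimple, so it is the standard one. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
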